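\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs,enumerate}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Leb}{\mathscr L}
\newcommand{\eps}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Df}{\mathsf D}
\newcommand{\cc}{\mathsf c}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ls}{\lesssim}
\newcommand{\lp}{\preceq}

\title[A lower bound for Bressan's mixing problem]{A lower bound with exponent $9/16$ for Bressan's mixing problem in 2D}
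\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a divergence-free vector field $b$ on the two-dimensional torus, we ask how large $\iint|Db|$ must be if the flow of $b$ mixes half of the torus down to scale $\eps$. Bressan conjectured a lower bound of order $|\log\eps|$, which has recently been disproved. We prove the lower bound $|\log\eps|^{9/16}$, up to a power of $\log|\log\eps|$. The same estimate gives a rate of stability for flows of planar BV fields. It also gives the renormalization property for fields whose $L^1$ modulus of continuity is $|h|\,|\log|h||^{\alpha}$ with $\alpha<9/16$. The proof follows the front along which one phase invades the other, and shows that a slip line travelling with this front cannot be supplied with enough mass.

\medskip
\noindent\textsc{Keywords}: continuity equation, mixing, BV vector fields, renormalization, Superposition Principle.

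\noindent\textsc{MSC (2020): 35Q49, 35F10, 37A25, 26B30.}
\end{abstract}

\maketitle

\section{Introduction and notation}

We are concerned with the \emph{continuity equation}
\begin{equation}\label{eq:ce}
\partial_t\rho+\dive(\rho b)=0
\end{equation}
on $[0,T]\times\T^2$, where $\T^2=\R^2/\mathbb Z^2$ and $\dive b=0$, and with the flow $X_t$ of $b$. The \emph{cost} of $b$ is
\[
M(b):=\int_0^T\!\!\int_{\T^2}|Db|\,dx\,dt .
\]
Our purpose is to bound, in terms of the cost alone, how finely the flow can mix.

Bounded solutions of \eqref{eq:ce} are unique and renormalized for Sobolev fields, by DiPerna and Lions \cite{DL}, and for BV fields, by Ambrosio \cite{Am}. Motivated by the Keyfitz--Kranzer system, Bressan made two conjectures on nearly incompressible flows of bounded cost. The first \cite{Br1} says that these flows form a precompact set. The corresponding renormalization property was proved for autonomous planar fields by Bianchini, Bonicatto and Gusev \cite{BBG}, and the full conjecture by Bianchini and Bonicatto \cite{BB}. These results give no rate. The second conjecture \cite{Br2} asks for one.

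\begin{definition}
Let $0<\vartheta<1/2$ and $A=\{0\le x_2<1/2\}\subset\T^2$. A smooth field $b$ \emph{mixes to scale $\eps$} if $X_T(A)$ and its complement each fill at least a fraction $\vartheta$ of every ball of radius $\eps$.
\end{definition}

\begin{conjecture}[Bressan's mixing conjecture, incompressible case]
If a divergence-free field $b$ mixes to scale $\eps$, then $M(b)\ge c(\vartheta)|\log\eps|$ for small $\eps$.
\end{conjecture}

Crippa and De Lellis \cite{CDL} proved this bound when the $L^1$ norm of $Db$ is replaced by an $L^p$ norm with $p>1$. Had\v zi\'c, Seeger, Smart and Street \cite{HSSS} proved it for a Hardy norm. For the $L^1$ norm it holds for time-dependent shears \cite{Co}; autonomous planar fields are studied in \cite{BM}.

In general the conjecture is false. Bou-Rabee and Cooperman \cite{BC} mix to scale $\eps$ at cost $O(|\log\eps|/\log|\log\eps|)$, using one moving slip line that works at all scales at once. This leaves the question of the true cost. The only general lower bound we know of in the literature is due to Huysmans and Said \cite{HS}, and it bounds $1/\eps$ by a tower of exponentials.

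Our main result is the following.

\begin{mthm}
There is an absolute constant $C$ with the following property. If a smooth divergence-free field $b$ on $[0,T]\times\T^2$ mixes to scale $\eps\le\eps_0(\vartheta)$, then
\[
M(b)\ \ge\ \frac{|\log\eps|^{9/16}}{(\log|\log\eps|)^{C}} .
\]
\end{mthm}

So a flow of cost $M$ cannot mix below the scale $\exp(-M^{16/9+o(1)})$. We do not prove that the exponent is optimal. The proof uses both the dimension and the exact condition $\dive b=0$.

We deduce the Main Theorem from an estimate for approximate trajectories. A \emph{family} is a finite Borel measure $\pi$ on absolutely continuous curves such that, for every $t$, the image of $\pi$ under $\gamma\mapsto\gamma(t)$ is at most $\Leb^2$. We say that $\pi$ \emph{$\eps$-follows} $b$ if
\[
\int\!\!\int_0^T|\gamma'(t)-b(t,\gamma(t))|\,dt\,d\pi(\gamma)\le\eps^{10}.
\]
Let $\chi_r$ be the normalized characteristic function of the ball $B_r$. Put
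\[
\mathcal R(\eps):=|\log\eps|^{-9/16}(\log|\log\eps|)^{C},
\]
where $C$ is a large absolute constant. In the next two statements $\eps$ is below an absolute threshold.

\begin{theorem}\label{thm:sep}
Let $b$ be smooth and divergence-free. Let $\pi_1,\pi_2$ be families that $\eps$-follow $b$ and start in two sets at distance at least $\eps^{1/3}$. Then their densities $\rho_1,\rho_2$ at time $T$ satisfy
\[
\int_{\T^2}\min\{\rho_1*\chi_\eps,\ \rho_2*\chi_\eps\}\,dx\le(1+M(b))\,\mathcal R(\eps).
\]
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}[\rm(1)]
\item Let $b$ be smooth and divergence-free. Let $\pi$ be a family of total mass $1$ that $\eps$-follows $b$. Then, for every $t$,
\[
\int\dist\big(\gamma(t),X_t(\gamma(0))\big)\,d\pi\le C(1+M(b))\,\mathcal R(\eps).
\]
\item Let $b\in L^1([0,T]\times\T^2)$ be divergence-free. Assume that for some $\alpha<9/16$ and all small $h$
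\[
\int_0^T\|b(t,\cdot+h)-b(t,\cdot)\|_{L^1}\,dt\le C|h|\,\big|\log|h|\big|^{\alpha}.
\]
Then \eqref{eq:ce} has exactly one bounded solution for each bounded initial datum, and every $C^1$ function of a bounded solution is again a solution.
\end{enumerate}
\end{corollary}

Part (1) applies in particular to the flow of any smooth divergence-free $\tilde b$ with $\|b-\tilde b\|_{L^1}\le\eps^{10}$. For $\alpha=0$, part (2) is Ambrosio's theorem in our setting. Logarithmic moduli in $L^p$ with $p>1$ are treated in \cite{DF}.

\subsection{Structure of the paper}

Suppose that the cost is much smaller than $K$, and that we have about $K^{16/9}=K^{3/2}\cdot K^{5/18}$ dyadic scales. We divide them into $K^{3/2}$ windows of $n=K^{5/18}$ scales each. In one window the $L^1$ norm of the mollified gradient changes by less than $K^{-1/2}$, so that $Db$ has an almost constant direction there. The use of this difference of norms together with the pigeonhole principle comes from \cite{HS}. Section~\ref{s:defect} collects its consequences.

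By discarding a few trajectories we can also arrange that the gradient spent near the remaining ones is at most $K$ per unit of their mass. Section~\ref{s:setting} states the resulting local problem: under these conditions an empty disc cannot be invaded.

In Section~\ref{s:front} we protect the disc by a Lipschitz front, which retreats by an area of about $K$ for each unit of mass that touches it. In Section~\ref{s:quiet} we show that the front hardly moves where little gradient travels with it.

The remaining case is the core of the paper. In Sections~\ref{s:structure} and~\ref{s:flat} we show that the front is then, at a suitable scale, a straight slip line with a few narrow dents. Such a line has to be fed with mass as it advances. In Section~\ref{s:curves} we prove that this is impossible. Moving the mass forward is affordable only if it is first gathered into a few large lumps. Gathering it requires relative motion along the front, which is available only inside the dents, and entering the dents is too expensive. These constraints balance at $n=K^{5/18}$.

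Section~\ref{s:main} contains the proofs of the results stated above.

\subsection{Notation}

\begin{itemize}
\item $B_r(y)$ is the open ball of centre $y$, and $B_r=B_r(0)$. We write $|A|$ for Lebesgue measure and $\fint$ for an average. If $W$ is an interval, $aW$ is the concentric interval of length $a|W|$.
\item A number is \emph{dyadic} if it is an integer power of $2$. For dyadic $r$ we put $v_r:=v*\chi_r*\chi_{r/2}*\chi_{r/4}*\cdots$. The kernel is supported in $\overline B_{2r}$, and $v_r$ is an average of translates of $v_s$ whenever $s<r$.
\item $K$ is a large number, and
\[
\lambda=\log K,\quad \Theta=\lambda^{C_0},\quad m=K^{1/18},\quad n=\lceil m^5\rceil,\quad \cc=\frac1{K^{1/2}\Theta},\quad \eta=\frac1{K\Theta}.
\]
Further, $\Gamma$ is the least dyadic number above $K^{100}$, and $\varrho=2^{-n}\Gamma^{-4}$.
\item $A\ls B$ means $A\le CB$, and $A\lp B$ means $A\le\lambda^CB$. In both cases $C$ is absolute and independent of $C_0$. Finally, $A\ll B$ means $A\lp\Theta^{-1/4}B$.
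\end{itemize}
The absolute constant $C_0$ is chosen last, so that $\ll$ beats each of the finitely many powers of $\lambda$ that occur. We shall often use
\begin{equation}\label{eq:num}
K/n\le m^{13},\qquad \cc/n\le m^{-14}\Theta^{-1},\qquad K\cc/n^2\le (m\Theta)^{-1}.
\end{equation}
We shall also use that, for a family $\pi$, a set $\mathsf T$ of curves and a function $w\ge0$,
\begin{equation}\label{eq:cs}
\int_{\mathsf T}w(\gamma(t))\,d\pi\le\min\big\{\|w\|_{L^1},\ \pi(\mathsf T)^{1/2}\|w\|_{L^2}\big\}.
\end{equation}

\section{The defect of the gradient}\label{s:defect}

For a $2\times2$ matrix $A$, let $|A|$ be the Frobenius norm, let $|A|_*$ be the sum of the singular values, and put $\Phi(A)=|A|+|A|_*$. The \emph{defect} of a smooth divergence-free field $v$ in a ball $B$ is
\[
\Df(v,B):=\int_B\Phi(Dv)-\Phi\Big(\int_BDv\Big).
\]
Write $\int_BDv$ as a nonnegative multiple of a trace-free matrix $P$ with $|P|=1$. Choose an orthogonal matrix $\Sigma$ with $\Sigma:P=|P|_*$, and set
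\[
\kappa:=(|Dv|-P:Dv)+(|Dv|_*-\Sigma:Dv),\qquad E:=\big|Dv-P|Dv|\big| .
\]
Both brackets are nonnegative, and
\begin{equation}\label{eq:E}
\int_B\kappa=\Df(v,B),\qquad E^2\le2\kappa|Dv| .
\end{equation}
Hence, for unit vectors $a,\xi$,
\begin{equation}\label{eq:mono}
a\cdot P\xi\ge c>0\quad\Longrightarrow\quad \partial_\xi(v\cdot a)\ge\tfrac c2|Dv|-\tfrac1c\kappa .
\end{equation}
The matrix $P$ has a singular value at least $1/\sqrt2$. So there are pairs of unit vectors $a_1,a_2$ and $\xi_1,\xi_2$, each pair making a fixed positive angle, such that
\begin{equation}\label{eq:pairs}
a_i\cdot P\xi_j\ge1/2\qquad(i,j=1,2).
\end{equation}

The first lemma says that large values of $v$ are paid for by the defect.

\begin{lemma}\label{l:sup}
If $B\supset B_3$, then $|v|\le C\int_{B_3}(|v|+|Dv|)+w$ in $B_1$, where $\|w\|_{L^2}\ls\Df(v,B)$.
\end{lemma}

\begin{proof}
Fix $i,j$. On each line parallel to $\xi_j$ that meets $B_1$, consider the mean of $v\cdot a_i$ over the segment $\{1\le y\cdot\xi_j\le2\}$. As a function of the line, this mean has $W^{1,1}$ norm, and hence supremum, at most $A:=C\int_{B_3}(|v|+|Dv|)$. The same holds for the opposite segment.

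By \eqref{eq:mono}, $|v\cdot a_i|\le A+2k_j$ in $B_1$, where $k_j(y)$ is the integral of $\kappa1_{B_3}$ along the line through $y$ parallel to $\xi_j$. As in Gagliardo's proof of the Sobolev inequality, $\int\min(k_1,k_2)^2\le\int k_1k_2\ls(\int_B\kappa)^2$.
\end{proof}

The second lemma says that the gradient propagates along straight tubes.

\begin{lemma}\label{l:tube}
Let $\tau$ be a unit vector orthogonal to a longest row of $P$. If $|s|\le L$ and $B\supset B_{|s|+4}$, then
\[
\int_{B_1}|Dv|\le C_L\Big(\int_{B_4(s\tau)}|Dv|+\int_{B_{|s|+4}}\kappa\Big).
\]
\end{lemma}

\begin{proof}
Take $\tau$ as the first coordinate direction. We may assume $s\ge3$. Up to sign, the component $g$ of $v$ corresponding to the longest row satisfies $\partial_2g\ge|Dv|/\sqrt2-E$ and $|\partial_1g|\le E$.

Let $\zeta=a(y_1)^2(2-|y_2|)_+^2$, where $a$ grows linearly from $0$ to $1$ on $[-2,s]$, returns linearly to $0$ on $[s,s+1]$, and vanishes elsewhere. On $\{y_1<s\}$ we have $|\nabla\zeta|^2\le C_L\partial_1\zeta$. Put $Z=\int_{y_1<s}|Dv|\,\partial_1\zeta$. The identity $\int\partial_2g\,\partial_1\zeta=\int\partial_1g\,\partial_2\zeta$ and \eqref{eq:E} give
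\[
Z\le C_L\Big(Z\int_{B_{s+4}}\kappa\Big)^{1/2}+C\int_{B_4(s\tau)}|Dv| .
\]
This proves the claim, since $\partial_1\zeta\ge1/C_L$ in $B_1$.
\end{proof}

Both lemmas will be used after translations and dilations. We also need an anisotropic form of Lemma~\ref{l:sup}. Given $N=N(x)\ge0$, we call a function $\phi(x,z)$ \emph{$N$-monotone} if $\partial_\xi\phi\ge-k$ for some $\xi=\pm(1,p)$ with $|p|\ls1$ and some $k\ge0$ with $\int k(x,z)\,dz\ls N(x)$.

\begin{lemma}\label{l:row}
Let $W$ be an interval and $a\ge0$ a constant. Assume that, for $x\in3W$, the function $\phi$ is $N$-monotone and $|\phi(x,z)|\le a+G(x)$ with $G\ge0$. Then for $x\in W$ we have $|\phi|\le a+3\fint_{3W}G+w$, where
\[
\int_{W\times\R} w^2\ls\int_{3W}G\int_{3W}N,\qquad \int_{A\times\R}w\ls|A|\int_{3W}N\quad\text{for all }A\subset W .
\]
If the hypotheses hold only in an interval of heights $z$, the conclusion holds at distance more than $3|p||W|$ from its ends.
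\end{lemma}

\begin{proof}
Let $w=(|\phi|-a-3\fint_{3W}G)_+$, so that $w\le G(x)$. On a line parallel to $\xi$, compare $\phi$ with its means over the two outer thirds of $3W$. This shows that $w$ is also bounded by the integral of $k$ along that line. Integrate this last bound over $A\times\R$, and the product of the two bounds over $W\times\R$.
\end{proof}

\section{Setting of the problem}\label{s:setting}

Let $u(t,\cdot)$ be a divergence-free field on $B_3$, smooth in space and measurable in time, and let $\pi$ be a family of curves. Put $u_*:=u_\varrho$ and
\[
\mu:=|Du_*|\,dy\,dt=\mu_t\,dt\qquad\text{on }[0,T]\times B_2 .
\]
A curve $\gamma$ \emph{visits} a set $Z\subset[0,T]\times B_2$ if $|\gamma(t)-y|<3\varrho$ for some $(t,y)\in Z$. For a dyadic square $Q$ of side $r$, let $B_Q$ be the concentric ball of radius $32r$. We assume the following.

\begin{enumerate}[(H1)]
\item $\int_0^T\!\int_{B_3}|Du|\le K$, and $\int_{B_{1/2}}|u_*|\ls\mu_t(B_{1/2})$ for every $t$.
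\item $\iint|\gamma'-u(t,\gamma)|\,1_{B_2}(\gamma)\,dt\,d\pi\le\varrho^{10}$, and no curve starts in $B_2$.
\item $\mu(Z)\le K\,\pi\{\gamma\text{ visits }Z\}+\cc$ for every Borel set $Z$.
\item We have
\[
\int_0^T\Big(\Df(u_*,B_2)+\sum_r\sum_Q\Df(u_{r/\Gamma},B_Q)\Big)dt\le\cc .
\]
Here $r$ runs over the dyadic numbers in $[\Gamma\varrho,2^{-7}]$, and $Q$ over the dyadic squares of side $r$ that meet $\overline B_1$.
\end{enumerate}

\begin{proposition}\label{p:local}
If $K$ is large enough and {\rm(H1)--(H4)} hold, then $\pi\{\gamma(T)\in B_{1/2}\}\le\eta$.
\end{proposition}

The proof occupies Sections~\ref{s:front}--\ref{s:curves}. We write $P_*(t)$ and $\kappa_*$ for the matrix and the density associated with $u_*(t,\cdot)$ in $B_2$.

\section{Construction of the front}\label{s:front}

Fix $\alpha_0=10^{-12}$. We construct a function $h(t,\theta)$, nonincreasing in $t$ and $1$-Lipschitz in the angle $\theta$, with $h(0,\cdot)=0$. The \emph{core} at time $t$ is the set $\{y:|y|\le e^{h(t,\arg y)}\}$, and the \emph{front} is its boundary. The rule of motion is a discrete analogue of the supercooled Stefan problem.

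Partition $B_2$ into $O(\varrho^{-2})$ cells of diameter at most $\varrho$. A curve is \emph{caught} when it first touches the current core, and it is then assigned to the cell of the contact point. We process the curves in order of contact and break ties by a Borel ordering. Note that $\pi$ has no atoms.

An \emph{event} occurs each time a cell has collected a new packet of curves of mass $\eta\varrho^4$. Let $t_i$ and $y_i$ be the time and place of the last contact in the $i$-th packet, and let $\theta_i=\arg y_i$. At time $t_i$ we replace $h$ by
\[
\min\{h,\ h_i+|\theta-\theta_i|\},
\]
where $h_i$ is chosen so that $\int h\,d\theta$ decreases by $\varrho^4$. The region removed from the core has area comparable to $\varrho^4$, and the apex of the cone is within $\varrho$ of $y_i$.

Since $h$ is $1$-Lipschitz, it changes on an arc containing $\theta_i$. We call the length $W_i$ of this arc the \emph{width} of the event. The removed region lies in $B_{2W_i}(y_i)$. On at least one side of the apex, the new graph rises with slope $1$ over an arc of length $W_i/2$.

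We stop as soon as $\int h\,d\theta\le-\alpha_0$. Thus the front stays within $2\sqrt{\alpha_0}$ of the unit circle, and the total caught mass is at most $2\alpha_0\eta+C\eta\varrho^2\le\eta$. If the construction has not stopped by time $T$, then Proposition~\ref{p:local} holds.

\emph{We assume from now on that it stops, and look for a contradiction.} We discard all later times, and call a curve \emph{free} if it has not been caught. The removed regions are disjoint and have total area at least $\alpha_0/2$.

\begin{lemma}\label{l:cap}
There is a set $Z_0$ with $\mu(Z_0)\le4/\Theta$ such that, for every Borel set $Z$,
\[
\mu(Z\setminus Z_0)\le2K\,\pi\{\gamma\text{ is free and visits }Z\}+\varrho^{10}.
\]
\end{lemma}

\begin{proof}
Consider $\mu(Z)-2K\pi\{\gamma\text{ is free and visits }Z\}$. Choose $Z_0$ at which this quantity is nonnegative and within $\varrho^{10}$ of its supremum. Comparison with $Z\cup Z_0$ gives the inequality. By (H3), $\mu(Z_0)\le\frac12\mu(Z_0)+K\eta+\cc$.
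\end{proof}

Three further quantities are $O(1/\Theta)$.

\begin{enumerate}[(i)]
\item Let $Z_1$ be the set of $(t,y)$ with $y$ in the core, at distance more than $3\varrho$ from the front. Only caught curves visit $Z_1$, so $\mu(Z_1)\le2/\Theta$ by (H3).

\item Let $\tau_*(t)$ be the direction given by Lemma~\ref{l:tube} for $P_*(t)$, and let
\[
Z_2=\big\{(t,y):\ \big||y|-1\big|\le10^{-4},\ |\tau_*(t)\cdot y|\ge1/8\big\}.
\]
The line through such a point $y$ in direction $\tau_*$ enters $B_{1-1/200}$. Covering by $O(1)$ small balls and using Lemma~\ref{l:tube}, we get $\mu(Z_2)\ls\mu(Z_1)+\cc\ls1/\Theta$.

\item Let $U(t,\theta)$ be the supremum of $|u_*|$ on the radial segment that runs from radius $1/2$ to depth $10\varrho$ below the front. By (H1) and integration along rays, $\iint U\,d\theta\,dt\ls\mu(Z_1)\ls1/\Theta$.
\end{enumerate}

Let $\beta$ be the sum of three measures on the plane: the spatial projections of $\mu$ restricted to $Z_0\cup Z_1\cup Z_2$ and of $\kappa_*\,dy\,dt$, and the image of $U\,d\theta\,dt$ under the map that sends $(t,\theta)$ to the corresponding point of the front. Then
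\begin{equation}\label{eq:beta}
\beta(\R^2)\ls1/\Theta .
\end{equation}

\section{Quiet points}\label{s:quiet}

Let $\mm_r$ be the spatial projection of $\mu$ restricted to the points $(t,y)$ at distance at most $r$ from the front at time $t$.

\begin{definition}
A point $y\in B_1$ is \emph{quiet} if $\mm_r(B_r(y))\le r^2/\lambda$ for some dyadic $r\in[\Gamma^2\varrho,2^{-7}]$. Otherwise it is \emph{loud}.
\end{definition}

\begin{proposition}\label{p:loud}
The set of loud points has area less than $\alpha_0/10$.
\end{proposition}

We prove this in Sections~\ref{s:structure}--\ref{s:curves}. First we show that it gives the desired contradiction.

\begin{proof}[Proof of Proposition~\ref{p:local}]
Let $r\in[\Gamma\varrho,2^{-7}]$ be dyadic. Let $\mathcal T_{i,r}$ be the set of times $t\le t_i$ at which the front meets $\overline B_{2r}(y_i)$. We call the $i$-th event \emph{calm at scale $r$} if $W_i\ls r$ and
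\begin{equation}\label{eq:calm}
\int_{\mathcal T_{i,r}}\Big(\frac{\mu_t(B_{20r}(y_i))}r+\fint_{B_{20r}(y_i)}|u_*|\Big)dt\ls\frac r\lambda .
\end{equation}

\emph{Step 1: most events are calm.} Suppose that the $i$-th removed region contains a quiet point $y$ at which the Hardy--Littlewood maximal function of $\beta$ is at most $1/\lambda$. We claim that the event is calm at some scale.

By the Poincar\'e inequality and the definition of $U$, the integral of the second term in \eqref{eq:calm} is at most a constant times the integral of the first, plus $C\beta(B_{20r}(y_i))/r$. So it is enough to estimate the first term.

If $W_i\le\Gamma^2\varrho/10$, take $r=r'/64$, where $r'$ is a scale at which $y$ is quiet. The gradient in question is then counted in $\mm_{r'}(B_{r'}(y))$.

If $W_i>\Gamma^2\varrho/10$, take $r$ within a factor $2$ of $10^{-4}W_i$, and let $t\le t_i$. Either $\{t\}\times B_{20r}(y_i)\subset Z_2$, or $|\tau_*(t)\cdot y_i|\le1/4$. In the second case, move from $y_i$ by $W_i/4$ along $\pm\tau_*(t)$, towards the side on which the new graph rises with slope $1$. The ball of radius $80r$ around the point reached lies at depth $\gtrsim W_i$ in the core after the event, and hence also in the core at time $t$. Lemma~\ref{l:tube} bounds $\mu_t(B_{20r}(y_i))$ by the gradient in that ball and the integral of $\kappa_*$ over $B_{W_i}(y_i)$. Altogether,
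\[
\int_0^{t_i}\mu_t(B_{20r}(y_i))\,dt\ls\beta(B_{3W_i}(y))\ls r^2/\lambda .
\]

This proves the claim. By \eqref{eq:beta}, the maximal inequality and Proposition~\ref{p:loud}, the events that are calm at no scale remove an area at most $\alpha_0/10+C\lambda/\Theta$.

\emph{Step 2: calm events remove little area.} For a dyadic square $Q$ of side $r$, let $\mathsf T_Q$ be the union of the packets of the events that are calm at scale $r$ and have $y_i\in Q$. Their removed regions are disjoint and lie within $Cr$ of $Q$, so
\[
\pi(\mathsf T_Q)\ls\eta r^2 .
\]
Before it is caught, each curve of the $i$-th packet travels a distance at least $r$ inside $B_{2r}(y_i)$. During this motion the curve is outside the core and $y_i$ is inside it, so the time lies in $\mathcal T_{i,r}$.

Apply Lemma~\ref{l:sup} to $u_{r/\Gamma}$ in the ball of radius $4r$ concentric with $Q$. By \eqref{eq:calm}, the bounded part of the velocity accounts for a distance $O(r/\lambda)$. Hence \eqref{eq:cs} gives
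\[
r\,\pi(\mathsf T_Q)\ls\pi(\mathsf T_Q)^{1/2}\int\Df(u_{r/\Gamma},B_Q)\,dt+\iint_{B_Q}|u-u_{r/\Gamma}|+\varrho^{10}.
\]
Divide by $r$ and sum over $Q$ and $r$. By (H1) and (H4), the calm packets have total mass at most $C(\eta^{1/2}\cc+nK/\Gamma+\varrho^6)\ls\eta\,\Theta^{-1/2}$. So the calm events remove an area $O(\Theta^{-1/2})$.

The total removed area is therefore less than $\alpha_0/2$, a contradiction.
\end{proof}

\section{Structure of the field near the front}\label{s:structure}

\emph{Until the end of Section~\ref{s:curves} we assume that the loud points have area at least $\alpha_0/10$.}

\subsection{Choice of a square}

Let $Q_r(y)$ be the dyadic square of side $r$ that contains $y$, and put $\Psi(s)=s-1-\log s\ge0$.

\begin{lemma}\label{l:mart}
Let $\sigma_r$ be measures on $B_2$ of mass at most $K$, nondecreasing in $r$. Let $a\in[1/K,1]$ and $M_r(y)=a+r^{-2}\sigma_r(Q_r(y))$. Then
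\[
\sum_{r\le1\text{ dyadic}}\ \int_{[-2,2)^2}\Big[\Psi\Big(\frac{M_{r/\Gamma}}{M_r}\Big)+\frac{(\sigma_r-\sigma_{r/\Gamma})(Q_r(y))}{r^2M_r}\Big]dy\ls\lambda^2 .
\]
\end{lemma}

\begin{proof}
The second term in the bracket is the mean of $1-M_{r/\Gamma}/M_r$ over $Q_r(y)$. So the integral equals $\int\log M_r-\int\log M_{r/\Gamma}$. The sum splits into $\log_2\Gamma\ls\lambda$ telescoping sums. Each is $O(\lambda)$, by Jensen's inequality and $M_r\ge a$.
\end{proof}

Apply the lemma to $\sigma_r=\mm_r$ with $a=\lambda^{-2}$, and to $\sigma_r=\beta$ with $a=1/\Theta$. Let $\mathfrak g_r$ be the spatial projection of $\mu$ restricted to the points of the core whose distance from the front lies in $[r/\Gamma,r]$. The masses of the $\mathfrak g_r$ with $r\ge2^{-n}$ add up to at most $C\lambda\mu(Z_1)\le1$.

We can therefore choose a dyadic $r\in[2^{-n},2^{-20}]$ at which the terms of these three sums are $\lp1/n$ and the term of (H4) is $\ls\cc/n$. By Chebyshev's inequality, the corresponding local bounds hold in all squares of side $r$, except for squares of total area $1/\lambda$. Choose one of the remaining squares, $Q_0$, which contains a loud point at distance $\gtrsim r$ from its boundary. Put
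\[
S:=\mm_r(Q_0)/|Q_0|,\qquad\varphi:=S/K .
\]
The loud point gives the lower bound in
\begin{equation}\label{eq:S}
1/\lambda\ls S\lp K .
\end{equation}

Dilate lengths and velocities by a common factor, and masses by its square, so that the side of $Q_0$ becomes a large absolute constant. We keep the names of all objects. In the new units,
\begin{equation}\label{eq:Q0}
\begin{gathered}
(\mm_r-\mm_{r/\Gamma})(Q_0)\lp \frac Sn,\qquad \mathfrak g_r(Q_0)\lp\frac1n,\qquad\int\Df(u_{r/\Gamma},B_{Q_0})\,dt\lp\frac\cc n,\\
\iint_{Q_0}\kappa_*\lp\cc,\qquad\iint_{Q_0}|Du|\lp K .
\end{gathered}
\end{equation}
Since $|s-1|\le\frac14+C\Psi(s)$, there is also a measure $\Delta$ of mass $\lp1/n$ such that each of the $\Gamma^2$ equal dyadic subsquares $q$ of $Q_0$ satisfies
\begin{equation}\label{eq:hom}
\big|\mm_{r/\Gamma}(q)-S|q|\big|\le S\big(\tfrac12|q|+\Delta(q)\big),\qquad\beta(q)\lp\Theta^{-1}\big(|q|+\Delta(q)\big).
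\end{equation}

\subsection{The field at a fixed time}

Use coordinates $(x,z)$ centred at the centre of $Q_0$, with the vertical unit vector $e_z$ pointing radially outwards. We consider only the times at which the front meets the new unit ball. In $Q_0$ the core is then $\{z\le H(t,x)\}$, where $H$ is $2$-Lipschitz in $x$ and nonincreasing in $t$.

Fix rectangles $R_1\Subset R_2\Subset R_3\Subset Q_0$ of absolute size, centred at $0$, each much larger than the previous one. We take $R_1$ of width $20$. We take all three so tall that the front stays at distance at least $10$ from their tops and bottoms.

Let $v^0=u_{r/\Gamma}$, and let $P,\kappa,E$ be associated with $v^0$ in $B_{Q_0}$. Let $\Lambda=\{|z-H|\le C/\Gamma\}$, with $C$ so large that outside $\Lambda$ the mollification does not see the gradient counted in $\mm_{r/\Gamma}$. Define the following functions of time:
\begin{gather*}
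s=\int_{R_2}|Dv^0|,\qquad o=\int_{R_2\setminus\Lambda}|Dv^0|,\qquad g=\int_{(R_3\setminus\Lambda)\cap\{z<H\}}|Dv^0|,\qquad k=\int\kappa,\\
f=\sqrt{ok}+k+g+K^{-60}s .
\end{gather*}
Let $N(t,x)$ be the integral of $\kappa+(k/s)|Dv^0|$ over the column of $R_2$ at $x$, so that $\int N\,dx\le2k$. By \eqref{eq:Q0},
\begin{equation}\label{eq:f0}
\int s\,dt\ls S,\quad\int o\,dt\lp\frac Sn,\quad\int f\,dt\lp f_0:=\frac{(S\cc)^{1/2}+1}n\le\Big(\frac\varphi{m\Theta}\Big)^{1/2}+m^{-5}.
\end{equation}

Let $v^+(t)$ and $v^-(t)$ be the means of $v^0$ over the top and bottom strips of height $1$ of $R_2$. The \emph{slip} is $J=v^+-v^-$, and $|J|\ls s$.

We use the following elementary fact several times. The difference between the value of a function at a point and its mean over one of these strips is bounded by its variation along the column from the point through the strip, plus $C$ times the integral of its gradient over the strip.

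\begin{lemma}\label{l:time}
For each $t$ there is $F_0(x)\ge0$ with $\int F_0\ls f$ such that, in $R_1$, we have $|v^0-v^-|\le F_0$ below $\Lambda$, and one of the following holds.
\begin{enumerate}
\item[\rm(D)] $|v^0-v^-|\le F_0$ and $\int|Dv^0|\,dz\le F_0$.
\item[\rm(R)] There is a unit vector $\tau$ of bounded slope such that $\tau\cdot Pe_z\gtrsim1$ and $|P\tau|\int_{R_1\setminus\Lambda}|Dv^0|\ls f$. The function $(v^0-v^-)\cdot\tau^\perp$ is $N$-monotone, and its modulus is at most $F_0$ outside $\Lambda$.
\end{enumerate}
If $|J|>C(o+f)$, then {\rm(R)} holds with $\tau=J/|J|$.
\end{lemma}

\begin{proof}
The bound below $\Lambda$ follows from the definition of $g$. Alternative (D) holds as soon as $\int_{R_1}|Dv^0|\ls f$.

If $|Pe_z|<1/10$, the direction in Lemma~\ref{l:tube} has slope at least $7$. We can then cover $R_1$ by $O(1)$ unit balls whose tubes end below $\Lambda$ in $R_3$. So $\int_{R_1}|Dv^0|\ls g+k$, and (D) holds.

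Suppose that $|Pe_z|\ge1/10$. Put $a=Pe_z/|Pe_z|$ and $\delta=|\det P|$. Since $P^2=-(\det P)\mathrm{Id}$, we have $|Pa|=\delta/|Pe_z|$. Moreover,
\[
|\partial_z(v^0\cdot a^\perp)|\le E,\qquad\partial_x(v^0\cdot a^\perp)=\pm\frac\delta{|Pe_z|}|Dv^0|+O(E).
\]
The first relation bounds $|(v^0-v^-)\cdot a^\perp|$ in $R_2$ by a function of $x$ whose integral is $\ls\sqrt{sk}+g$. Integrating the second against a cutoff function, we then obtain
\begin{equation}\label{eq:delta}
\delta\int_{R_1}|Dv^0|\ls\sqrt{sk}+g .
\end{equation}
Fix a small absolute constant $c_1$, and then a much smaller one $c_2$.

\emph{Case 1: $o+k+g\ge c_2s$.} Then $\sqrt{sk}+g\ls f$. If $\delta\ge c_1$, then \eqref{eq:delta} gives (D). Otherwise we take $\tau=a$, and the two bounds by $f$ and $F_0$ in (R) have just been proved.

\emph{Case 2: $o+k+g<c_2s$.} We can write $J=\int_{R_2}\varpi\,\partial_zv^0$, where the weight $\varpi\ge0$ is bounded and equals a positive constant on $\Lambda$. Thus
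\[
J=Pe_z\int\varpi|Dv^0|+O(\sqrt{sk}).
\]
So $|J|\gtrsim s$, and $\tau:=J/|J|$ satisfies $|\tau-a|\ls\sqrt{k/s}$. Also $\int_{R_1}|Dv^0|\gtrsim|J|-Co\gtrsim s$, so \eqref{eq:delta} gives $\delta\ls\sqrt{k/s}+g/s$. In particular $\delta<c_1$ and $|P\tau|\,o\ls f$. Since $\dive v^0=0$,
\[
\int_{R_2\setminus\Lambda}|\nabla(v^0\cdot\tau^\perp)|=\int_{R_2\setminus\Lambda}|\partial_\tau v^0|\ls\sqrt{ok}+|P\tau|\,o\ls f .
\]
As $v^+\cdot\tau^\perp=v^-\cdot\tau^\perp$, this gives the bound by $F_0$ on both sides of $\Lambda$.

Whenever $\tau$ has been defined, $|P\tau|\ls\delta+\sqrt{k/s}$, and $|P\tau|$ is much smaller than $|Pe_z|$. So $\tau$ has bounded slope.

It remains to prove monotonicity. Up to a fixed rotation by a right angle, $Dv^0$ is a symmetric matrix $A$, and $\partial_\tau(v^0\cdot\tau^\perp)=\pm A\tau\cdot\tau$. Work in an eigenbasis of the correspondingly rotated $P$, with eigenvalues $|p_1|\le|p_2|$. Then $|p_1|\ge\delta$, and the rotated $\Sigma$ is diagonal. After a change of sign we may assume that its first entry is $+1$ and that $p_1\ge0$. From $|A|_*\ge|A_{11}|+|A_{22}|$ we get $A_{11}\ge-\kappa$. Since $|A_{12}|\le E$ and $|\tau_2|\ls|P\tau|$,
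\[
A\tau\cdot\tau\ge A_{11}\tau_1^2-C\kappa-C(\delta^2+k/s)|A| .
\]
Where $E\ge\delta|A|/2$, we have $\delta^2|A|\ls\kappa$. Elsewhere $A_{11}\ge\delta|A|/2$, which absorbs the term $C\delta^2|A|$ because $\delta<c_1$. Hence $A\tau\cdot\tau\ge-C(\kappa+(k/s)|A|)$, as required.

Finally, if $|J|>C(o+f)$, then (D) and Case 1 are both impossible.
\end{proof}

\subsection{Column bounds}

Put $\rho=K^{-30}$ and $v=v^0*\chi_\rho$. From now on all functions of $x$ are averaged by the same convolution. The words \emph{above} and \emph{below} refer to the layer $\{|z-H|\le10\rho\}$.

Let $O_0(t,x)$ be $o(t)$ plus the column integrals of two densities, mollified as $u_*$ is to produce $v^0$: the density of the part of $\mu$ not counted in $\mm_{r/\Gamma}$, and $\kappa_*$. Then $|v-v^+|\ls O_0$ above and $|v-v^-|\ls O_0$ below. Put
\[
V=|J|+O_0+N+F_0 .
\]
In $R_1$ we have $|v-v^-|+\int|Dv^0|*\chi_\rho\,dz\ls V$. This is clear in case (D). In case (R) it follows from \eqref{eq:mono} applied to $\partial_z(v^0\cdot\tau)$.

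Choose $\omega=\lambda^Cf_0/S$ so that $\omega^{-1}\int f\,dt\le S/\lambda$. Then $K^{-2}\le\omega\lp1/n$. Define
\[
F=F_0+N+f+\omega V+\sqrt{O_0N}+|P\tau|\int_{R_1\setminus\Lambda}|Dv^0|\,dz,\qquad O=O_0+F,
\]
where the last term of $F$ is omitted in case (D). By \eqref{eq:S}, \eqref{eq:Q0} and \eqref{eq:f0},
\begin{equation}\label{eq:OFN}
\iint O\,dx\,dt\lp S/n,\qquad\iint F\,dx\,dt\lp f_0,\qquad\iint N\,dx\,dt\lp\cc/n .
\end{equation}

The layer $\Lambda$ occupies a fraction $O(K^{-70})$ of each ball of radius $\rho$. So in case (R) we have, \emph{everywhere} in the interior of $R_1$,
\begin{equation}\label{eq:normal}
|(v-v^-)\cdot\tau^\perp|\ls F_0+K^{-60}V,\qquad \int(F_0+K^{-60}V)\,dx\ls f+K^{-60}\!\int O_0\,dx .
\end{equation}
We add the last, negligible, term to $f$. This does not affect \eqref{eq:f0} or \eqref{eq:OFN}.

By the \emph{image} of a density in $(t,x)$ we mean its image under $(t,x)\mapsto(x,H(t,x))$. Let $G(t,x)$ be the mollified column integral of the part of $\mu$ counted in $\mm_{r/\Gamma}$. Let $U(t,x)$ now denote the mean of the function $U$ of Section~\ref{s:front} over the points of the front within $C\rho$ of $(x,H)$. Up to displacements of size $C\rho$, the image of $G$ is $\mm_{r/\Gamma}$ in the unit ball, and the image of $U$ is at most $C\beta$.

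The mollification of $|Du_*|$ lies between $|Dv^0|$ and $|Dv^0|$ plus the mollification of $\kappa_*$. Hence
\begin{equation}\label{eq:G}
G\ls|J|+O,\qquad|J|\ls G+O,\qquad|v^-|\ls U+F .
\end{equation}
We apply \eqref{eq:hom} only to balls and parallelograms much larger than $\rho$. After smearing $\Delta$ at scale $C\rho$, the displacements affect only the constants.

\subsection{A common direction}

Put $\ell=K^{-3}$.

\begin{lemma}\label{l:dir}
There are a point $y_0\in B_{1/2}$ and a unit vector $e$ of slope at most $3$ with the following properties.
\begin{enumerate}[\rm(1)]
\item The images of $O$, $F$, $N$ and the measure $\Delta$ give to $B_\ell(y_0)$ masses $\lp\ell^2S/n$, $\ell^2f_0$, $\ell^2\cc/n$ and $\ell^2/n$ respectively.
\item If the front meets $B_\ell(y_0)$ at a time of type {\rm(R)}, and $\sigma=|\tau\cdot e^\perp|$, then in $B_\ell(y_0)$
\[
\sigma|v-v^-|+\sigma\int|Dv|\,dz\ls F .
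\]
\end{enumerate}
\end{lemma}

\begin{proof}
Call a time \emph{good} if $|J|>C(\int O_0\,dx+f/\omega)$. By \eqref{eq:G}, the other times contribute only $O(S/\lambda)$ to $\iint G$. By \eqref{eq:hom} and Chebyshev's inequality, we can choose $y_0=(x_0,z_0)$ so that (1) holds and the front meets $B_\ell(y_0-10\ell e_z)$ at some good time $t_*$. At that time the front lies below $B_\ell(y_0)$, so all the times in (2) precede $t_*$. Put $e=\tau(t_*)=J(t_*)/|J(t_*)|$.

At a time of type (R), let $\psi$ be a stream function of $v-v^-$. Integration along paths of bounded slope shows that $\psi$ has oscillation $O(f)$ below the layer, and we normalize it so that $|\psi|\ls f$ there. By \eqref{eq:normal},
\begin{equation}\label{eq:psi}
|\psi|\ls f\quad\text{on every segment parallel to $\tau$ that reaches the region below the layer.}
\end{equation}

\emph{The front is flat at time $t_*$.} Choose columns $x_\pm\in x_0\pm[1/2,1]$ on which $O_0$ is a small multiple of $|J|$ and $V\ls|J|$. Join the points $(x_\pm,H(x_\pm)+10\rho)$ along the graph of $H+10\rho$. The increment of $\psi$ is $O(f+\rho|J|)$. It also equals the vector product of $J$ with the chord, up to $O(\int O_0\,dx)$. So $e$ is nearly parallel to the chord, and its slope is at most $3$.

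Let $\mathcal L$ be the line parallel to $e$ through $y_0-20\ell e_z$, a point below the layer. By \eqref{eq:psi}, $|\psi|\ls f\le\omega|J|$ on $\mathcal L$. On the columns $x_\pm$, on the other hand, $|\psi|\gtrsim|J|(z-H-C\rho)-Cf$ for $z>H$. Hence the points of these two columns that lie $C\omega$ under $\mathcal L$ are below the layer. Since $H$ is nonincreasing in time, they are below the layer at all times $t\le t_*$.

\emph{Proof of {\rm(2)}.} If $\sigma\le C'\omega$, the claim follows from $F\ge\omega V$. Suppose that $\sigma>C'\omega$, with $C'$ large. Every line parallel to $\tau$ that meets $B_{c\sigma}(y_0)$ then passes under one of those two points. So $|\psi|\ls f$ in this ball, by \eqref{eq:psi}.

Let $\phi=(v-v^-)\cdot\tau$. Up to an error $O(F)$, the derivative $\partial_z\psi$ is $\phi$ times a constant of modulus $\gtrsim1$. So the means of $\phi$ over vertical segments of length comparable to $\sigma$ in this ball are $O(f/\sigma+F)$. By \eqref{eq:mono}, $\partial_z\phi\ge c|Dv|-C\kappa*\chi_\rho$. Compare with one segment above $B_\ell(y_0)$ and one below it. This gives $|\phi|+\int|Dv|\,dz\ls f/\sigma+F$ in $B_\ell(y_0)$, which proves (2).
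\end{proof}

We make a last change of variables. We apply the area-preserving shear $(x,z)\mapsto(x,z-px)$ that makes $e$ horizontal, and then dilate by $K^5$. The ball $B_\ell(y_0)$ becomes a region $\mathcal B$ of size $K^2$. The layer has thickness $O(K^{-25})$, and $H$ is $5$-Lipschitz. Write $v=(v_1,v_2)$. Whenever the front meets $\mathcal B$, the following hold in $\mathcal B$.

\begin{enumerate}[(P1)]
\item $|v-v^+|\ls O$ above, $|v-v^-|\ls F$ below, and $|v-v^+|\ls|J|+O$ everywhere.
\item $v_2-v_2^-$ is the sum of two $N$-monotone functions, each of modulus $\ls F$.
\item Two uniformly independent components of $v$ are $N$-monotone.
\item The integral of $|\partial_xv|$ over the part of a column above the layer is $\ls F$.
\end{enumerate}

Property (P3) follows from \eqref{eq:pairs}, since one of $\xi_1,\xi_2$ has bounded slope. In case (D), (P2) follows from (P3), and (P4) is immediate. In case (R), (P2) follows by splitting $v-v^-$ along $\tau$ and $\tau^\perp$. Here the component along $\tau$ carries the factor $\sigma$, and it is $N$-monotone by \eqref{eq:mono}, with $\xi$ at a small fixed angle from $e_z$. Property (P4) follows from $|\partial_ev|\le|\partial_\tau v|+\sigma|Dv|$ and $|\partial_\tau v^0|\le E+|P\tau||Dv^0|$.

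Finally, by (H2) and \eqref{eq:Q0},
\begin{equation}\label{eq:err}
\iint|\gamma'-v(t,\gamma)|\,1_{\mathcal B}(\gamma)\,dt\,d\pi\lp K^{15}\cdot\rho K=K^{-14}.
\end{equation}

\section{Flat times}\label{s:flat}

The first lemma shows that a dent in the front costs gradient away from the front.

\begin{lemma}\label{l:flat}
Let $W$ be an interval of length at least $1$ over which the front lies well inside $\mathcal B$, and let $1/K\le a\le1$. If $x\in W$ and $H(t,x)\le\max_WH(t,\cdot)-a$, then
\[
|J(t)|\ls O(t,x)+\frac1a\int_WF(t,x')\,dx' .
\]
\end{lemma}

\begin{proof}
Let $\zeta=\max_WH$. The columns on which $H\ge\zeta-a/4$ have measure $\gtrsim a$. Choose one of them, $x'$, with $F(x')\ls a^{-1}\int_WF$.

Consider the rectangle between the columns $x,x'$ and the heights $\zeta-3a/4$, $\zeta-a/2$. The flux of $v-v^-$ out of it is zero. Its side at $x$ is above the layer, and its side at $x'$ is below. So (P1) and (P2) give $a|J_1|\ls aO(x)+\int_WF$. They also give $|J_2|\ls O(x)$.
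\end{proof}

Define
\[
X_0=\lambda^2S,\qquad d=\begin{cases}\min\{1/100,\ \varphi^{1/2}m^{3/2}\}&\text{if }\varphi\ge m^{-7},\\[2pt]1/100&\text{if }\varphi<m^{-7}.\end{cases}
\]
Then $d\ge m^{-2}$, and \eqref{eq:f0} gives
\begin{equation}\label{eq:fd}
1/n\le f_0\ll d^2 .
\end{equation}

Partition the $x$-axis into intervals $I$ of length $X_0$, and put $\zeta_I(t)=\max_IH(t,\cdot)$. The \emph{dents} are the sets
\[
D_I(t)=\{x\in I:\ H(t,x)<\zeta_I(t)-d/100\}.
\]
By \eqref{eq:G} and Lemma~\ref{l:flat}, $\int_{D_I}G\ls\int_IO+(X_0/d)\int_IF$. Let $\Delta'$ be $\Delta$ plus $1/S$ times the image of $G$ restricted to the dents. By Lemma~\ref{l:dir}(1), its mean density in the central part of $\mathcal B$ is $\lp f_0/d$.

For each $I$, push the measures $(\int_IO)\,dt$, $(\int_IF)\,dt$ and $(\int_IN)\,dt$ to the $z$-axis by $\zeta_I$, and project $\Delta'$ restricted to $I\times\R$ to the same axis. By Lemma~\ref{l:dir}(1) and the one-dimensional maximal inequality, there are an interval $I$ and a height in the central part of $\mathcal B$ at which the maximal functions of these four measures have their average size, up to powers of $\lambda$.

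Translate this height and the centre of $I$ to $0$, and drop the index $I$. For $d\le Y\le100X_0$ we then have
\begin{equation}\label{eq:cell}
\begin{gathered}
\int_{|\zeta|\le Y}\int_IO\lp\frac SnX_0Y,\qquad\int_{|\zeta|\le Y}\int_IF\lp f_0X_0Y,\qquad\int_{|\zeta|\le Y}\int_IN\lp\frac\cc nX_0Y,\\
\Delta'(I\times[-2Y,2Y])\lp\frac{f_0}dX_0Y\ll dX_0Y .
\end{gathered}
\end{equation}

\begin{lemma}\label{l:times}
Let $d\le Y\le100X_0$, and let $A\subset[-Y,Y]$ be an interval with $|A|\ge\max\{d/10,\,dY/100\}$.
\begin{enumerate}[\rm(1)]
\item We have $\int_{\zeta\in A}|J|\,dt\gtrsim S|A|$. Moreover, there is a time $t$ with $\zeta(t)\in A$ and $|D(t)|\lp X_0Y/(n|A|)$.
\item If $t<t'$, $\zeta(t),\zeta(t')\in A$ and $|D(t')|\le X_0/2$, then $\int_t^{t'}|J|\ls S|A|$ and $\int_t^{t'}|v^-|\ll|A|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:hom} and \eqref{eq:cell}, the image of $G$ gives mass $\gtrsim SX_0|A|$ to $I\times\frac12A$, even after the dents are removed. This mass comes from times with $\zeta\in A$. Since $G\ls|J|+O$, and the contribution of $O$ is $\ll SX_0|A|$, the first claim follows.

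By \eqref{eq:cell} and \eqref{eq:fd}, at one of these times $J\ne0$ and
\[
\int_IO\lp|J|\frac{X_0Y}{n|A|},\qquad\int_IF\lp|J|\frac{f_0Y}{|A|}\ll|J|\,d .
\]
Lemma~\ref{l:flat} then gives $O\gtrsim|J|$ on $D(t)$, and the second claim follows.

(2) By monotonicity, throughout $[t,t']$ the function $H$ is within $d/100$ of $A$ on $I\setminus D(t')$. Integrate the last two inequalities of \eqref{eq:G} over this set, and use \eqref{eq:hom} and \eqref{eq:cell}.
\end{proof}

We fix two sequences of times by Lemma~\ref{l:times}(1). The times of the events of Section~\ref{s:front} will not be needed again.

The first sequence is $t_0<t_1<\dots<t_{\bar k}$, with $\bar k=2\lceil1/(2d)\rceil$. It satisfies
\begin{equation}\label{eq:tk}
\zeta(t_k)\in[-kd-d/10,\,-kd],\qquad|D(t_k)|\lp\frac{X_0}{nd},\qquad|D(t_0)|\lp\frac{X_0}n .
\end{equation}
We call $[t_k,t_{k+1}]$ the \emph{$k$-th slice}. By Lemma~\ref{l:times},
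\begin{equation}\label{eq:slice}
Sd\ls\int_{t_k}^{t_{k+1}}|J|\,dt\ls Sd,\qquad\int_{t_k}^{t_{k+1}}|v^-|\,dt\ll d .
\end{equation}

The second sequence goes back in time: $t_0=s_0>s_1>\dots>s_{\bar\imath}$. Put $z_i=4^id$, and let $\bar\imath$ be the first index with $z_i\ge X_0$. For $i\ge1$ we have
\begin{equation}\label{eq:si}
\zeta(s_i)\in[z_i,\,1.1z_i],\qquad|D(s_i)|\lp\frac{X_0}n,\qquad\int_{s_i}^{s_{i-1}}|v^-|\,dt\ll z_i .
\end{equation}

\section{Trajectories near the front}\label{s:curves}

We now complete the proof of Proposition~\ref{p:loud}. Let $W$ be an interval with $3W\subset I$. By Lemma~\ref{l:row} and (P1)--(P4), for $x\in W$ and $|z|\ls X_0$,
\begin{align}
|v_2-v_2^-|&\ls\fint_{3W}F+w_1,&&\|w_1\|_{L^2}^2\ls\int_{3W}F\int_{3W}N,\label{eq:w1}\\
|v-v^+|&\ls|J|+\fint_{3W}O+w_2,&&\|w_2\|_{L^2}^2\ls\int_{3W}O\int_{3W}N,\label{eq:w2}\\
|v-v^+|&\ls\fint_{3W}O+w_3\ \text{ if }z\ge\zeta+d,&&\|w_3\|_{L^2}^2\ls\int_{3W}O\int_{3W}F .\label{eq:w3}
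\end{align}
For \eqref{eq:w3} we use horizontal lines and (P4). Lemma~\ref{l:row} also gives
\begin{equation}\label{eq:w1A}
\int_{A\times\R}w_1\ls|A|\int_{3W}N\qquad\text{for }A\subset W .
\end{equation}

Below we average over sets of curves of mass at least $K^{-2}$, and compare with lengths of order at least $d$. The error \eqref{eq:err} is therefore negligible. So is the displacement inside the layer, whose thickness is $O(K^{-25})$. We omit both.

\subsection{Selection of trajectories}

Put
\[
X_1=\min\big\{X_0/1000,\ \Theta^{1/2}\varphi^{1/2}m^{29/2}\big\}.
\]
Cover $\frac1{100}I$ by consecutive intervals $W_l$ of length $X_1$. From time $t_0$ on, let them move with the velocity $v_1^+(t)$. By \eqref{eq:slice}, they move by $O(S)=O(X_0/\lambda^2)$ up to time $t_{\bar k}$. Let $Z^l$ be the set of points of the layer with
\[
t\in[t_{\bar k/2},t_{\bar k}],\qquad \dist(x,W_l(t))\le K^{-20},\qquad z\ge-2 .
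\]

\begin{lemma}\label{l:track}
There are disjoint sets $\mathsf T_l$ of free curves such that every curve of $\mathsf T_l$ visits $Z^l$, $\pi(\mathsf T_l)\le\varphi X_1$, and $\sum_l\pi(\mathsf T_l)\gtrsim\varphi X_0$.
\end{lemma}

\begin{proof}
Let $Z$ be the union of at least half of the sets $Z^l$. At each time considered, $H\ge-3/2$ outside the small set $D(t_{\bar k})$. So \eqref{eq:G}, \eqref{eq:cell} and \eqref{eq:slice} give $\mu(Z)\gtrsim SX_0$. By \eqref{eq:hom}, $\mu(Z\cap Z_0)\le\beta(I\times[-2,2])\lp X_0/\Theta\ll SX_0$. Lemma~\ref{l:cap} shows that the free curves visiting $Z$ have mass at least $c\varphi X_0$.

Now choose the sets $\mathsf T_l$ one after another among the unused free visitors of $Z^l$, each as large as possible subject to $\pi(\mathsf T_l)\le\varphi X_1$. If half of them reach this bound, we are done. Otherwise all free visitors of at least half of the sets $Z^l$ have been chosen, and we are done again.
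\end{proof}

We call the curves of $\bigcup_l\mathsf T_l$ \emph{tracked}. Each has a visiting time $t(\gamma)\le t_{\bar k}$, which we choose measurably, and at that time its height is at most $-1/3$. Its \emph{drift} is
\[
R(\gamma)=\int_{t_0}^{t(\gamma)}|\gamma'-v^+|\,dt .
\]
We shall show that most tracked curves start above the height $-d$ and have drift at most $X_1$. We then show that such curves cannot descend to the height $-1/3$.

\begin{lemma}\label{l:stay}
The tracked curves with $R>X_0/1000$ have mass $\ls\lambda^{-2}\varphi X_0$.
\end{lemma}

\begin{proof}
Follow each tracked curve backwards from $t(\gamma)$, until time $t_0$ or until the accumulated drift is $X_0/1000$. It stays over $\frac1{10}I$. Use \eqref{eq:w2} with $W=\frac13I$, together with \eqref{eq:cs}, \eqref{eq:cell} and \eqref{eq:slice}. The mean accumulated drift is at most
\[
CS+\lambda^C\Big(\frac Sn+\Big(X_0\frac{K\cc}{n^2}\Big)^{1/2}\Big)\ls S .
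\]
We conclude by Chebyshev's inequality.
\end{proof}

\subsection{Few curves wait in the dents}

\begin{lemma}\label{l:wait}
The free curves which at time $t_0$ lie over $\frac1{10}I$, at a height in $[-X_0,-d]$, have mass $\ll\varphi X_0$.
\end{lemma}

\begin{proof}
Put $A_0=[-d,-d/2]$, and $A_i=[z_i/2,\,3z_i/4]$ for $i\ge1$. Follow such a curve backwards in time.

Suppose that at time $s_i$ it is not above the bottom of $A_i$, as is the case for $i=0$. A free curve satisfies $z\ge H(t,x)$, and $H(t,\cdot)\ge H(s_i,\cdot)$ for $t\le s_i$. So, as long as the curve stays under the top of $A_i$, it remains over one component of $D(s_i)$. Therefore either it crosses $A_i$ over $D(s_i)$ during $[s_{i+1},s_i]$, or at time $s_{i+1}$ it is under $A_{i+1}$.

By \eqref{eq:si}, the total horizontal displacement in this process is $\lp X_0/n$. The process cannot reach $i=\bar\imath$, because the Lipschitz bound on $H$ would then give $|D(s_i)|\gtrsim X_0$. So the curve crosses some $A_i$.

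Use \eqref{eq:w1} with $W=\frac13I$. By \eqref{eq:si} and \eqref{eq:cell}, the terms $|v^-|$ and $\fint_IF$ move the curve by $\ll z_i$ during $[s_{i+1},s_i]$. By \eqref{eq:w1A}, the curves that cross $A_i$ therefore have mass at most
\[
\frac C{z_i}|D(s_i)|\int_{s_{i+1}}^{s_i}\!\int_IN\lp\frac{X_0}n\cdot\frac\cc nX_0\lp\varphi X_0\frac{K\cc}{n^2}.
\]
We sum over the $O(\lambda)$ values of $i$ and use \eqref{eq:num}.
\end{proof}

\subsection{Few curves drift far}

Let $X=2^jX_1\le X_0/500$, with $j\ge0$. Group the intervals $W_l$ into consecutive moving intervals $W=W(t)$ of length $X$. By \eqref{eq:cell}, all but a fraction $\lambda^{-3}$ of them satisfy
\begin{equation}\label{eq:typ}
\int_{t_0}^{t_{\bar k}}\!\!\int_{15W}O\lp\frac SnX,\qquad\int_{t_0}^{t_{\bar k}}\!\!\int_{15W}F\lp f_0X,\qquad\int_{t_0}^{t_{\bar k}}\!\!\int_{15W}N\lp\frac\cc nX .
\end{equation}
We call these intervals \emph{typical}. By Lemma~\ref{l:track}, the others carry a tracked mass $\ls\lambda^{-3}\varphi X_0$. A tracked curve that belongs to $W$ and has $R\le X$ stays over $4W(t)$ during $[t_0,t(\gamma)]$.

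\begin{lemma}\label{l:drift}
Let $j\ge1$, and let $W$ be typical. Let $\mathsf T$ be the set of tracked curves that belong to $W$, lie above the height $-d$ at time $t_0$, and satisfy $X/2<R\le X$. Then $\pi(\mathsf T)\le\lambda^{-3}\varphi X$, unless $X_1=X_0/1000$.
\end{lemma}

\begin{proof}
Assume that $X_1<X_0/1000$. Then $X_1=\Theta^{1/2}\varphi^{1/2}m^{29/2}$ and $\varphi\ge m^{-7}$. From \eqref{eq:f0} and the definition of $d$ we obtain
\begin{equation}\label{eq:X1}
\frac S{nd}\ll X_1,\qquad m^{13}d\ll X_1,\qquad m^{13}f_0\lp m^{-2}X_1 .
\end{equation}
Suppose that $\pi(\mathsf T)>\lambda^{-3}\varphi X$. At a time of the $k$-th slice, we call a curve \emph{high} if $z\ge-(k-1)d$, \emph{deep} if $z<-(k+5)d$, and \emph{shallow} otherwise.

\emph{Step 1: only deep curves can drift.} We estimate the mean of $R$ over $\mathsf T$, using \eqref{eq:cs}, \eqref{eq:typ} and \eqref{eq:X1}.

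By \eqref{eq:w3} on $5W$, the high part contributes $\lp S/n+(Xm^{13}f_0)^{1/2}\ll X$.

A free curve outside the layer is above it. So by (P1) the shallow part contributes
\[
\ls\frac d{\pi(\mathsf T)}\iint_{5W}O\lp m^{13}d\ll X .
\]

For the deep part we use \eqref{eq:w2}. The terms other than $|J|$ contribute $\lp S/n+(X/m)^{1/2}\ll X$.

Hence three quarters of $\mathsf T$ satisfy
\begin{equation}\label{eq:deep}
\int_{\{t\le t(\gamma):\ \gamma\text{ is deep}\}}|J|\,dt\gtrsim X .
\end{equation}

\emph{Step 2: wide dents carry little slip.} Let $a=\lambda^CS/n$, so that $a\ll X$. Call a time $t$ of the $k$-th slice \emph{wide} if
\[
|\{x\in15W(t):\ H(t,x)\le-(k+3)d\}|>a,
\]
and \emph{narrow} otherwise. By \eqref{eq:tk} and \eqref{eq:X1}, the interval $15W(t)$ is not contained in $D(t_{k+1})$. So the maximum of $H(t,\cdot)$ on it is at least $-(k+2)d$. At wide times Lemma~\ref{l:flat} therefore gives
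\[
|J|\ls\frac1a\int_{15W}O+\frac1d\int_{15W}F .
\]
By \eqref{eq:typ} and \eqref{eq:fd}, if the exponent in $a$ is large enough, then
\begin{equation}\label{eq:wide}
\int_{\rm wide}|J|\,dt\le X/\lambda .
\end{equation}
By \eqref{eq:slice}, the number of slices that consist only of wide times is $\nu_0\ls X/(\lambda Sd)$.

\emph{Step 3: narrow dents are hard to enter.} Define
\[
\mathcal D(t)=\big\{(x,z):\ H(t,x)\le z,\ \ |\{x':|x'-x|\le5X,\ H(t,x')\le z\}|\le a\big\}.
\]
The part of $\mathcal D(t)$ over $5W(t)$ projects to a subset of the $x$-axis of measure at most $a$. To see this, apply the definition at points of that part whose heights approach the supremum. With $w_1$ from \eqref{eq:w1} on $5W(t)$, put
\[
L(\gamma)=\int_{t_0}^{t(\gamma)}(w_11_{\mathcal D})(t,\gamma(t))\,dt .
\]
By \eqref{eq:w1A}, the mean of $L$ over $\mathsf T$ is $\lp a(\cc/n)/\varphi\lp K\cc/n^2$. So we can fix a curve $\gamma\in\mathsf T$ that satisfies \eqref{eq:deep} and
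\begin{equation}\label{eq:L}
L(\gamma)\lp(m\Theta)^{-1}.
\end{equation}

Call a slice \emph{active} if it contains a narrow time $t\le t(\gamma)$ at which $\gamma$ is deep. Let $\nu$ be the number of active slices. By \eqref{eq:deep}, \eqref{eq:wide} and \eqref{eq:slice},
\begin{equation}\label{eq:nu}
\nu Sd\gtrsim X .
\end{equation}
In particular $\nu\ge\max\{1,\nu_0\}$.

Let the $k$-th slice be active, and let $t$ be such a narrow time. The curve starts above $-d$, so there is a last time $t'<t$ at which its height is $-(k+4)d$. The \emph{$k$-th crossing} is the time interval from $t'$ until the height first reaches $-(k+5)d$. Different crossings take place in different strips, so their interiors are disjoint.

During $[t',t]$ the curve stays over one component of $\{H(t,\cdot)\le-(k+4)d\}$, because it is free and $H$ is nonincreasing in time. This component has length at most $a$, since $t$ is narrow. The points within $5X$ of it lie in $15W(t)$. By monotonicity again, $\gamma(t'')\in\mathcal D(t'')$ at every time $t''$ of the crossing.

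In the slices of index at most $k-2$, the curve is deep during the $k$-th crossing. If such a slice is contained in the crossing, it is therefore either active or entirely wide. The crossing meets at most four other slices. So all the crossings together meet at most $5\nu+\nu_0\le6\nu$ slices.

Now integrate \eqref{eq:w1} over the crossings, during which the curve descends by $\nu d$ in total. By \eqref{eq:slice}, the velocity $v^-$ contributes $\ll\nu d$. The term $\fint F$ contributes $\lp f_0\ll d$. Hence
\begin{equation}\label{eq:nud}
\nu d\ls L(\gamma)\lp(m\Theta)^{-1}.
\end{equation}

If $\varphi\ge m^{-5}$, then $d\ge1/m$, and \eqref{eq:nud} contradicts $\nu\ge1$. If $\varphi<m^{-5}$, then
\[
\nu Sd\lp\varphi m^{17}\le\varphi^{1/2}m^{29/2}\ll X_1,
\]
which contradicts \eqref{eq:nu}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{p:loud}]
There are $O(\lambda)$ values of $j$. By Lemmas~\ref{l:track}--\ref{l:drift}, a mass $\gtrsim\varphi X_0$ of tracked curves start above the height $-d$ and have $R\le X_1$. If $X_1=X_0/1000$, Lemma~\ref{l:drift} is not needed for this. Hence some typical interval $W$ of length $X_1$ carries a set $\mathsf T$ of such curves with $\pi(\mathsf T)\gtrsim\varphi X_1$.

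Each of these curves descends by at least $1/4$ while staying over $5W(t)$. In \eqref{eq:w1}, the terms $|v^-|$ and $\fint F$ account for a displacement $\ll1$. So \eqref{eq:cs} and \eqref{eq:typ} give
\[
1\lp\frac{X_1f_0\,\cc}{n\varphi}.
\]
Insert the bound \eqref{eq:f0} for $f_0$. For its first term use $X_1\le\Theta^{1/2}\varphi^{1/2}m^{29/2}$, and for its second use $X_1\lp\varphi m^{18}$. By \eqref{eq:num},
\[
1\lp\big(m^{14}+m^{13}\big)\frac{m^{-14}}\Theta\ls\frac1\Theta .
\]
This is false if $C_0$ is large enough.
\end{proof}

\section{Mixing and renormalization: proof of the Main Theorem}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Write $M=M(b)$, and define $K$ by $|\log\eps|=K^{16/9}\Theta\lambda$. It is enough to bound the integral by $C(1+M)/K$.

\emph{Step 1: discarding trajectories.} Let $\pi$ be one of the two families. For a Borel set $\mathsf A$ of curves, consider the open set and the number
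\begin{gather*}
\mathcal U_r(\mathsf A)=\{(t,y):\ \dist(y,\gamma(t))<r\text{ for some }\gamma\in\mathsf A\},\\
\mathcal F_r(\mathsf A)=K\pi(\mathsf A)-\iint_{\mathcal U_r(\mathsf A)}|Db| .
\end{gather*}
Start from the set of all curves. For the dyadic $r\in[\eps,\eps^{1/2}]$, in decreasing order, choose $\mathsf A_r\subset\mathsf A_{2r}$ which maximizes $\mathcal F_r$ among the subsets of $\mathsf A_{2r}$, up to an error $\eps^{10}$. The sets $\mathcal U_r:=\mathcal U_r(\mathsf A_r)$ shrink as $r$ decreases. Since $\mathcal F_r(\mathsf A_r)\ge\mathcal F_{2r}(\mathsf A_{2r})-\eps^{10}$, the total discarded mass is at most $(1+M)/K$.

Given $Z$, compare $\mathsf A_r$ with the set obtained by removing the curves that pass within $r$ of $Z$. This gives
\begin{equation}\label{eq:cap}
\iint_{Z\cap\mathcal U_r}|Db|\le K\,\pi\{\gamma\in\mathsf A_r:\ \dist(\gamma(t),y)<r\text{ for some }(t,y)\in Z\}+\eps^{10}.
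\end{equation}

\emph{Step 2: choice of the window.} By convexity, $\mathcal E(r)=\iint\Phi(Db_r)$ is nonincreasing in $r$, and it is at most $3M$. The range $[\eps,\eps^{1/2}]$ contains $\gtrsim K^{3/2}\Theta\lambda$ disjoint windows $[\varrho R,8R]$ with $R$ dyadic. For one of them, and for both families,
\begin{equation}\label{eq:window}
\mathcal E(\varrho R)-\mathcal E(8R)+\iint_{\mathcal U_{8R}\setminus\mathcal U_{\varrho R}}|Db|\ls\frac MK\cdot\frac\cc\lambda .
\end{equation}
We restrict each family to its set $\mathsf A=\mathsf A_{\varrho R}$.

\emph{Step 3: moving discs.} Let $Y_t$ be the flow of $b_{R/8}$, which preserves area. For $x\in\T^2$ put
\[
u(t,y)=R^{-1}\big(b(t,Y_t(x)+Ry)-\partial_tY_t(x)\big)
\]
at the times when some curve of $\mathsf A$ lies in $B_{2R}(Y_t(x))$, and $u=0$ at all other times. Transform the curves in the same way, and divide masses by $R^2$.

For every $x$, at least one of the two families has no curve starting in $B_{2R}(x)$. That family satisfies (H2), because $\varrho R\ge\eps$. The second part of (H1) is the Poincar\'e inequality, since $u_*$ has zero mean against a bounded kernel supported in $\overline B_{1/4}$. The first part of (H1) fails only for a set of $x$ of measure $O(M/K)$.

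At the times when $u\ne0$, the disc $B_{3R}(Y_t(x))$ lies in the time section of $\mathcal U_{8R}$. Moreover, $\mu(Z)$ is at most the integral of $|Du|$ over the spatial $2\varrho$-neighbourhood of $Z$. So \eqref{eq:cap} and \eqref{eq:window} give (H3), outside a set of $x$ of measure $O(M/K)$.

For dyadic $s<r$, convexity gives
\[
\frac1{|B_r|}\iint\Df(b_s,B_r(y))\,dy\,dt=\mathcal E(s)-\iint\Phi(Db_s*\chi_r)\le\mathcal E(s)-\mathcal E(r).
\]
Therefore the mean over $x$ of the left side of (H4) is at most $C\lambda(\mathcal E(\varrho R)-\mathcal E(8R))$. So (H4) also holds outside a set of measure $O(M/K)$.

\emph{Step 4: conclusion.} For all the remaining $x$, Proposition~\ref{p:local} shows that one of the two restricted families has mass at most $\eta R^2$ in $B_{R/2}(Y_T(x))$ at time $T$. Adding the discarded curves, we obtain
\[
\int\min\{\rho_1*\chi_{R/2},\ \rho_2*\chi_{R/2}\}\ls\frac{1+M}K .
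\]
The integral of a minimum does not decrease when both functions are convolved with $\chi_{R/4}$, and $\chi_\eps*\chi_{R/4}\ls\chi_{R/2}$. The theorem follows.
\end{proof}

In the two remaining proofs, let $A_1$ and $A_2$ be the two halves of the torus with the $\eps^{1/3}$-neighbourhood of their common boundary removed.

\begin{proof}[Proof of the Main Theorem]
Apply Theorem~\ref{thm:sep} to the trajectories of $b$ that start in $A_1$ and in $A_2$, weighted by Lebesgue measure. If $b$ mixes to scale $\eps$, we obtain
\[
\vartheta-4\eps^{1/3}\le(1+M(b))\,\mathcal R(\eps).
\]
For $\eps\le\eps_0(\vartheta)$ this is the claim, with $C$ increased by one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) Reverse time on $[0,t]$. Apply Theorem~\ref{thm:sep} to the curves of $\pi$ with $\gamma(t)\in A_1$, and to the trajectories of $b$ that end in $A_2$. Since $\int\min\{\rho_1,\rho_2\}\le\int\min\{\rho_1*\chi_\eps,\rho_2*\chi_\eps\}$, we get
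\[
\pi\{\gamma(t)\in A_1,\ X_t(\gamma(0))\in A_2\}\le(1+M(b))\,\mathcal R(\eps).
\]
Average over the vertical translates of the pair $(A_1,A_2)$. This bounds the mean vertical distance between $\gamma(t)$ and $X_t(\gamma(0))$, up to $O(\eps^{1/3})$. The horizontal distance is treated in the same way.

(2) We use the Superposition Principle \cite{Am,AC}. It states that a nonnegative solution $\rho$ of \eqref{eq:ce} with $\rho b\in L^1$ is represented by a measure on integral curves of $b$ whose marginal at each time $t$ is $\rho(t)\Leb^2$.

Let $b^\delta$ be a standard mollification of $b$ at the spatial scale $\delta$, further smoothed in time, and let $X^\delta$ be its flow. We may assume $\alpha\ge0$. For small $\delta$ we can arrange that $M(b^\delta)\le C|\log\delta|^\alpha$ and $\|b-b^\delta\|_{L^1}\le\delta^{1/2}$.

Let $\pi$ be any measure that represents the solution $\rho\equiv1$. Part (1), with $\eps=\delta^{1/20}$, shows that $X_t^\delta(\gamma(0))\to\gamma(t)$ in $L^1(\pi)$. So $X^\delta_t$ converges in $L^1$ to a map $X_t$ that does not depend on $\pi$, and $\gamma(t)=X_t(\gamma(0))$ for $\pi$-a.e.\ $\gamma$. Reversing time shows that $X_t$ is a.e.\ invertible.

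Now let $\rho$ be a solution with $0\le\rho\le1$. The sum of two measures representing $\rho$ and $1-\rho$ represents the constant $1$. Hence $\rho(t,X_t(x))=\rho(0,x)$ for a.e.\ $x$. By linearity this formula holds for every bounded solution. Conversely, it defines a solution for every bounded datum, as one sees by weighting $\pi$ with $\rho(0,\gamma(0))$. Existence, uniqueness and the renormalization property follow.
\end{proof}

\end{document}
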